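# The Huygens principle and its nonlinear wake for the Boltzmann and Landau equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the pointwise space-time structure of localized perturbations of a Maxwellian in three dimensions. The result covers the nonlinear Boltzmann equation with or without angular cutoff for all $-3<\gamma\le1$, and the Landau equation with Coulomb interaction. The solution is an explicit Navier–Stokes–Fourier wave plus a pointwise smaller remainder, and it is confined to the sound cone up to diffusive spreading. For smooth solutions that relax to equilibrium, no smallness is needed. For small data with cutoff, no smoothness is needed. We also determine exactly how the strong Huygens principle fails: behind the sound front the pressure has an explicit nonlinear wake of order $t^{-9/2}$.

## 1. Introduction

Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $F=\mu+\sqrt\mu f$. The equation $\partial_tF+v\cdot\nabla_xF=Q(F,F)$ on $\mathbb R^3_x\times\mathbb R^3_v$ becomes
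$$\partial_tf+v\cdot\nabla_xf=Lf+\Gamma(f,f),\qquad f(0)=f_0. \tag{1}$$
We treat three families of collision operators:

* **(a)** Boltzmann with kernel $|v-v_*|^\gamma b(\vartheta)$, $-3<\gamma\le1$, and Grad's cutoff $0<b\le C|\cos\vartheta|$.
* **(b)** Boltzmann without cutoff: $-3<\gamma\le1$ and $b\sin\vartheta\approx\vartheta^{-1-2\sigma}$, $0<\sigma<1$.
* **(c)** Landau with Coulomb interaction.

The sound speed is $c=\sqrt{5/3}$. Throughout,
$$\tau=1+t,\quad r=|x|,\quad \rho_0=\sqrt\tau+r,\quad \rho_1=\sqrt\tau+|r-ct|,\quad H=\frac{\sqrt\tau}{\rho_1},\quad \Omega=1+\frac{(r-ct)_+}{\sqrt\tau}.$$

### 1.1 Previous results

The generalized Huygens principle describes a solution as a sound shell of height $t^{-2}$, a central diffusion wave of height $t^{-3/2}$, and a tail $r^{-3}$ between them. For compressible Navier–Stokes it goes back to Hoff–Zumbrun [8] and Liu–Wang [14]. Liu and Yu [15] began the kinetic theory, for hard spheres.

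The best nonlinear three-dimensional results I know are those of Lin, Wang and Wu, for hard spheres [12] and for cutoff potentials with $0\le\gamma<1$ [13]. For small data, [13] bounds the nonlinear part by $\tau^{-1/2}\rho_0^{-3}+\tau^{-3/2}\rho_1^{-2}$ in $r\le(c+\delta)t$.

For soft potentials $L$ has no spectral gap. Lin, Lyu, Wang and Wu [10] proved, for cutoff kernels with $-2<\gamma<0$, the uniform rate $\tau^{-3/2}$ and spatial decay in $\langle x\rangle>2Mt$ with $M$ large. They do not obtain the wave structure, and neither does the linear theory [11] when $\gamma<0$. For the Landau equation there are linear pointwise results [20]. I know of no nonlinear Huygens principle for (b), for (c), or for (a) with $\gamma<0$.

### 1.2 New results

Let $P$ be the orthogonal projection of $L^2_v$ onto $\mathcal N=\ker L$, and let $P^\perp=I-P$. Define $p[g],u[g],\varsigma[g]$ by
$$Pg=\Big(\tfrac15p|v|^2+u\cdot v+\tfrac12\varsigma(|v|^2-5)\Big)\sqrt\mu .$$
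Thus $p[f]=\frac13\int|v|^2(F-\mu)\,dv$ is the pressure perturbation and $u[f]$ is the momentum. Let $(\bar p,\bar u,\bar\varsigma)=\int(p,u,\varsigma)[f_0]\,dx$ be the five conserved quantities. With $\mathsf a=v_1v_2\sqrt\mu$ and $\mathsf b=v_1(|v|^2-5)\sqrt\mu$, the transport coefficients are
$$\nu=-\langle L^{-1}\mathsf a,\mathsf a\rangle>0,\qquad \kappa=-\tfrac1{10}\langle L^{-1}\mathsf b,\mathsf b\rangle>0,\qquad \alpha=\tfrac23\nu+\tfrac13\kappa .$$

Write $k=|\xi|$ and $\omega=\xi/k$. Define the $\mathcal N$-valued wave $f_*$ by its coordinates:
$$\begin{aligned}
\hat p_*&=e^{-\alpha k^2\tau}\big(\bar p\cos ckt-ic\,\bar u\cdot\omega\sin ckt\big),\qquad \hat\varsigma_*=e^{-\kappa k^2\tau}\bar\varsigma,\\
\hat u_*&=e^{-\alpha k^2\tau}\big(\bar u\cdot\omega\cos ckt-ic^{-1}\bar p\sin ckt\big)\omega+e^{-\nu k^2\tau}\big(\bar u-(\bar u\cdot\omega)\omega\big).
\end{aligned}$$
Our profiles are
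$$\Psi_{j,N}=\rho_0^{-3-j}\Omega^{-N}+\tau^{-2-j/2}H^N\quad(j=0,1),\qquad \mathcal R_N=\Psi_{1,N}+\rho_0^{-2}\rho_1^{-3/2}\Omega^{-N}.$$

Put $|g|_\ell=\|\langle v\rangle^\ell g\|_{L^2_v}$ and $\|g\|_m=\sum_{|\beta|\le m}\|\langle v\rangle^m\partial^\beta_{x,v}g\|_{L^2_{x,v}}$. In case (a) with $\gamma\ge0$, derivatives in $v$ are omitted from all norms. Call a global solution **$K$-regular** if
$$\|\langle x\rangle^Kf_0\|_K+\sup_{t\ge0}\|f(t)\|_K<\infty\qquad\text{and}\qquad \lim_{t\to\infty}\|f(t)\|_0=0 .$$
Small, smooth, localized data give $K$-regular solutions in all three cases (§1.3).

**Theorem A (Huygens principle).** *In cases (a), (b), (c), for every $N\ge8$ there is $K$ such that every $K$-regular solution satisfies*
$$|f-f_*|_N\le C\,\mathcal R_N,\qquad |f_*|_N\le C\,\Psi_{0,N}\qquad(t\ge0,\ x\in\mathbb R^3),$$
*with $C$ depending on $f$.*

**Theorem B (rough data).** *In case (a), for every $N\ge8$ there are $K$ and $\varepsilon_0>0$ with the following property. If $\varepsilon=\sup_{x,v}\langle x\rangle^K\langle v\rangle^K|f_0|\le\varepsilon_0$, then (1) has a global mild solution with*
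$$\sup_v\,\langle v\rangle^N|f-f_*|\le C\varepsilon\,\mathcal R_N .$$

In particular, $f$ decays faster than any prescribed power of $\tau+r$ in the region $r\ge ct+\tau^{1/2+\epsilon}$, once $K$ is large. If $(\bar p,\bar u)\ne0$, the theorems and (17) below give
$$\|f(t)\|_{L^q_xL^2_v}\approx t^{-2+5/(2q)}\quad(1\le q\le2),\qquad \|F(t)-\mu\|_{L^1_{x,v}}\approx t^{1/2}\qquad(t\to\infty).$$

For the linearized equation with Schwartz data, the pressure decays faster than any power of $t$ strictly between the centre and the front. The next theorem shows that the nonlinear equation behaves differently. To my knowledge it is new even for hard spheres. For $\omega\in S^2$ put
$$\mathcal D_\omega=(\omega\cdot\nabla)^2-\tfrac13\Delta-\tfrac{2}{3c}\,\partial_t\,\omega\cdot\nabla,\qquad
\mathcal D_0=\frac{7\big((\bar u\cdot\nabla)^2-\frac13|\bar u|^2\Delta\big)}{9(8\pi\nu)^{3/2}}-\frac{10\,\bar\varsigma\,\partial_t\,\bar u\cdot\nabla}{9(4\pi(\nu+\kappa))^{3/2}}.$$
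With $C_*=\pi^{-5/2}c^{-1/2}\alpha^{-3/2}$, define for $0<r<ct$
$$\mathcal P=\frac{C_*}{64}\int_{S^2}(\bar p+c\,\bar u\cdot\omega)^2\,\mathcal D_\omega\frac{(ct-x\cdot\omega)^{1/2}}{(c^2t^2-r^2)^{3/2}}\,\frac{d\omega}{4\pi}+\mathcal D_0\frac{(t-r/c)^{-3/2}}{4\pi c^2r}. \tag{2}$$
This function is homogeneous of degree $-9/2$ in $(t,x)$.

**Theorem C (nonlinear wake).** *In cases (a), (b), (c) there is $K$ such that every $K$-regular solution satisfies*
$$p[f](t,x)=\mathcal P(t,x)+o(t^{-9/2})\qquad(t\to\infty),$$
*uniformly for $x/t$ in compact subsets of $\{0<|X|<c\}$. The mean of $\mathcal P$ over the sphere $|x|=r$ is*
$$-\frac{C_*}{336}\Big(\bar p^2+\frac{c^2}3|\bar u|^2\Big)\frac{(ct-r)^{-7/2}-(ct+r)^{-7/2}}{r}. \tag{3}$$

So the exponent $9/2$ is sharp whenever the perturbation carries net energy or momentum.

We do not optimize $K$. We also do not recover the stretched-exponential far-field bounds that [10] obtains under exponential velocity weights.

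### 1.3 Known facts used, and conventions

We use the following standard properties of the collision operators [3, 4, 5, 6, 18].

* **(C1)** $L$ is self-adjoint on $L^2_v$, commutes with $O(3)$, and satisfies $\langle Lg,g\rangle\le-c_0|P^\perp g|_{-2}^2$.
* **(C2)** For each $\ell\ge0$, $L-iv\cdot\xi$ generates a semigroup $U(t,\xi)$ on $L^2_\ell=\{|g|_\ell<\infty\}$, and $\operatorname{Re}\langle Lg,\langle v\rangle^{2\ell}g\rangle\le C_\ell|g|^2_{-2}$.
* **(C3)** The symmetrized $\Gamma$ is a continuous bilinear map on the Schwartz space, $P\Gamma=0$, and $L=2\Gamma(\sqrt\mu,\cdot)$. In case (a) with $\gamma\ge0$, $\Gamma$ is also continuous on $\bigcap_\ell L^2_\ell$.

Two more facts, specific to cutoff kernels, are stated in §5.

The known existence theorems imply the following. For every $K$ there is $K'$ such that, if $F_0\ge0$ and $\|\langle x\rangle^{K'}f_0\|_{K'}$ is small, there is a global solution with $\sup_t\|f\|_K$ small. For (b) this is [17]. For (c) it is [19, Theorem 1.1] with two equal species. For (a) with $\gamma<0$ see [9, §3]. These solutions decay by Step 1 of §4, so they are $K$-regular. Case (a) with $\gamma\ge0$ is covered at the end of §5.

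In §4 and §6 we argue as if $f$ were $K$-regular for every $K$. Each conclusion uses finitely many norms, chosen independently of $f$, and this gives the stated finite $K$. The symbol $\star$ denotes convolution in $x$ and over $0\le s\le t$.

**Method.** We replace spectral theory by a finite Chapman–Enskog expansion with an initial layer, in the spirit of Grad [3]. This loses velocity weights, and $\Gamma$ may lose derivatives. The wave interactions gain a power of $t$, so interpolation absorbs both losses. Interpolation against high norms is used in related ways in [2, 13, 17]. The wake is a kinetic form of Lighthill's quadrupole radiation [16]. We obtain it pointwise with the scaling vector field, as in Klainerman's method for wave equations.

## 2. The linearized equation

A family of operators is $\mathcal O(\varphi)$ if for every $\ell$ there is $\ell'$ such that its norm from $L^2_{\ell'}$ to $L^2_\ell$ is at most $C_\ell\varphi$.

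### 2.1 Decay at fixed frequency

The first lemma is essentially known [17]. Its proof uses a Kawashima-type functional.

**Lemma 1.** *Let $k_1=\min(1,k)$. For every $m$, $U=\mathcal O((1+k_1^2t)^{-m})$ and $e^{tL}P^\perp=\mathcal O(\tau^{-m})$.*

*Proof.* Take $\xi=ke_1$ and $g=Ug_0$. Let $\varrho=\langle g,\sqrt\mu\rangle$ and $g'=Pg-\varrho\sqrt\mu$. The kernel of $P^\perp v_1$ on $\mathcal N$ is spanned by $\sqrt\mu$, so $|P^\perp v_1Pg|_0\gtrsim|g'|_0$. The equation gives
$$\tfrac d{dt}\operatorname{Re}\langle iP^\perp v_1Pg,g\rangle\le-k|P^\perp v_1Pg|_0^2+C(1+k)|g|_{-2}|P^\perp g|_{-2},$$
$$\tfrac d{dt}\operatorname{Re}\langle i\varrho v_1\sqrt\mu,g\rangle\le-\tfrac k2|\varrho|^2+Ck\big(|g'|_0^2+|P^\perp g|_{-2}^2\big).$$
Let $\mathcal I$ be the first functional plus a small multiple of the second. For small $\delta$, the quantity $\mathcal E=|g|_0^2+\delta k(1+k^2)^{-1}\mathcal I$ is comparable to $|g|_0^2$. By (C1),
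$$\dot{\mathcal E}\le-c_1\mathcal D,\qquad \mathcal D=|P^\perp g|_{-2}^2+k_1^2|Pg|_0^2 .$$

If $k\ge1$, (C2) gives $\frac d{dt}|g|_\ell^2\lesssim\mathcal D$. If $k\le1$, then $h=P^\perp g$ solves
$$\dot h=(L-ikv_1)h+ikPv_1h-ikP^\perp v_1Pg,$$
and (C2) gives $\frac d{dt}|h|^2_\ell\lesssim\mathcal D$. In both cases $|g(t)|_\ell\lesssim|g_0|_\ell$.

By Hölder's inequality, $\dot{\mathcal E}\le-c_2k_1^2\mathcal E^{1+2/\ell}|g_0|_\ell^{-4/\ell}$. Hence $|g|_0\lesssim(1+k_1^2t)^{-\ell/4}|g_0|_\ell$, and interpolation gives the weighted bounds. If $k=0$ and $Pg_0=0$, then $\mathcal D=|g|^2_{-2}$ and the same argument applies. ∎

Consequently $L^{-1}P^\perp=-\int_0^\infty e^{tL}P^\perp dt=\mathcal O(1)$.

### 2.2 The fluid part

Fix $n\ge2$ and let $\mathsf T=-iv\cdot\xi$. Let $J_0$ be the inclusion of $\mathcal N$, and set
$$A_j=P\mathsf TJ_{j-1},\qquad J_j=L^{-1}\Big(\sum_{i=1}^{j-1}J_{j-i}A_i-P^\perp\mathsf TJ_{j-1}\Big).$$
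Starting from $M_0=P$ and $Y_0=e^{tL}P^\perp$, set $M_j=\int_0^\infty P\mathsf TY_{j-1}\,ds$ and
$$Y_j(t)=-e^{tL}\sum_{i=1}^jJ_iM_{j-i}+\int_0^te^{(t-s)L}P^\perp\mathsf TY_{j-1}\,ds-\int_t^\infty P\mathsf TY_{j-1}\,ds .$$
Each object with index $j$ is a homogeneous polynomial of degree $j$ in $\xi$. By induction and Lemma 1, $Y_j=\mathcal O(k^j\tau^{-m})$ for every $m$.

Let $J,A,M,Y$ be the sums over $j\le n$. Then $PJ=I$ and $M_1=-P\mathsf TL^{-1}P^\perp$. For $k\le1$,
$$(L+\mathsf T)J-JA=\mathcal O(k^{n+1}),\quad (\partial_t-L-\mathsf T)Y=-\mathsf TY_n,\quad JM+Y(0)-I=\mathcal O(k^{n+1}). \tag{4}$$

The $5\times5$ matrix $A(\xi)$ is $O(3)$-equivariant. It therefore acts by a scalar $\lambda_T$ on the range of the projection
$$\Pi_T:(p,u,\varsigma)\mapsto(0,\,u-(u\cdot\omega)\omega,\,0),$$
and it preserves the three-dimensional complement. On that complement, $A(ke_1)/k$ has the simple eigenvalues $0,\pm ic$ at $k=0$. So the eigenvalues $\lambda_0,\lambda_\pm$ of $A(ke_1)$ and their projections $\Pi_0,\Pi_\pm$ are analytic for small $k$.

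The reflection $v_1\mapsto-v_1$ conjugates $A(ke_1)$ to $A(-ke_1)$. Hence $\lambda_0$ and $\lambda_T$ are even in $k$, and
$$\lambda_T=-\nu k^2+O(k^4),\quad\lambda_0=-\kappa k^2+O(k^4),\quad\lambda_\pm=\pm i\big(ck+k^3b(k^2)\big)-k^2a(k^2),$$
with $a,b$ analytic and $a(0)=\alpha$. The quadratic terms are $\langle A_2e,e\rangle$ for the unit eigenvectors
$$e=v_2\sqrt\mu,\qquad (|v|^2-5)\sqrt{\mu/10},\qquad (|v|^2/\sqrt{15}\pm v_1)\sqrt{\mu/2}$$
of $A_1$. In particular $|e^{tA}|\lesssim e^{-c_1k^2t}$ for small $k$.

Let $\chi(\xi)$ be a smooth radial cutoff supported in this range and equal to $1$ near $0$. Define
$$G=\chi Je^{tA}M,\qquad Z=U-G .$$

**Lemma 2.** *For every $\beta$, $\partial_\xi^\beta Z=\mathcal O(\tau^{|\beta|+(1-n)/4})$ uniformly in $\xi$. Moreover, if $i+|\beta|\le j$, then $|\partial_t^i\partial_\xi^\beta Zg|_0$ is at most $\tau^{j+(1-n)/4}\langle\xi\rangle^j$ times a fixed weighted Sobolev norm of $g$.*

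*Proof.* By (4), Duhamel's formula and Lemma 1, on the support of $\chi$ we have
$$U-Je^{tA}M-Y=\mathcal O\big(k^{n+1}\tau(1+k^2t)^{-m}\big)$$
for every $m$. Both $\chi Y$ and $(1-\chi)U$ are $\mathcal O(\tau^{-m})$. Thus $Z=\mathcal O(\tau^{(1-n)/2})$.

Repeated use of Duhamel's formula for $U$ and $e^{tA}$ gives $\partial_\xi^\beta Z=\mathcal O(\tau^{|\beta|})$. Now apply $\|\cdot\|_{C^j}\lesssim\|\cdot\|_{C^0}^{1/2}\|\cdot\|_{C^{2j}}^{1/2}$ on unit cubes in $\xi$. For the second claim use unit cubes in $(t,\xi)$, together with $\partial_t^iU=U(L+\mathsf T)^i$ and (C3). ∎

### 2.3 The kernel of the fluid part

Let $\mathcal H$ be the class of smooth symbols with
$$|\partial_t^j\partial_\xi^\beta h|\lesssim\tau^{|\beta|/2-j}(1+\tau k^2)^{-m}\qquad\text{for all }j,\beta,m .$$
It contains all Schwartz functions of $\sqrt\tau\,\xi$. By the chain rule it also contains $\Phi(\xi,tk^2)$ whenever $\Phi(\xi,z)$ is smooth, compactly supported in $\xi$, and exponentially decaying with all derivatives as $z\to+\infty$.

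Put
$$W=\frac{\delta(r-ct)}{4\pi cr},\quad \hat W=\frac{\sin ckt}{ck},\qquad V=\frac{\mathbf 1_{r<ct}}{4\pi r},\quad \hat V=\frac{1-\cos ckt}{k^2},$$
$$\mathcal G_0=\mathcal H+\sum_i\xi_i\hat W\mathcal H+\sum_{i,j}\xi_i\xi_j\hat V\mathcal H,\qquad\mathcal G_1=\sum_i\xi_i\mathcal G_0\subset\mathcal G_0 .$$
Symbols may take values in a fixed finite-dimensional space of $\mathcal O(1)$ operators. Note that $\cos(ckt)\,\mathcal H\subset\mathcal G_0$.

**Lemma 3.** *The kernel of a symbol in $\mathcal G_j$ is bounded by $C_N\Psi_{j,N}$ for every $N$.*

*Proof.* For $t\le1$ the symbol is bounded in the Schwartz space. For $t\ge1$, rescale $x$ by $\sqrt\tau$ and let $R=ct/\sqrt\tau\approx\sqrt\tau$. We must bound the rescaled kernel by
$$\langle x\rangle^{-3-j}\langle(r-R)_+\rangle^{-N}+R^{-1}\langle r-R\rangle^{-N}.$$
The factor in $\mathcal H$ becomes convolution with a function $\varphi$ from a bounded set of Schwartz functions. The bound is clear for derivatives of $\varphi$, and for their convolutions with $R^{-1}\delta(r-R)$.

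It remains to treat $\partial^\beta(r^{-1}\mathbf 1_{r<R})*\varphi$ with $|\beta|=2+j$. Split $r^{-1}\mathbf 1_{r<R}$ smoothly into a piece with $r\lesssim1$, a piece with $|r-R|\lesssim1$, and a smooth remaining piece. Put the derivatives on $\varphi$ for the first two pieces, and on the piece itself for the third. Each resulting term obeys the bound. ∎

We have $\hat f_*=G_*P\hat f_0(0)$, where
$$G_*=e^{-\nu k^2\tau}\Pi_T+e^{-\kappa k^2\tau}\Pi_0(0)+e^{-\alpha k^2\tau}\big[\cos(ckt)\,(I-\Pi_T-\Pi_0(0))+\hat WA_1\big].$$

**Lemma 4.** *$G_*\in\mathcal G_0$, $\ \partial_tG_*\in\mathcal G_1$, and $G-G_*P\in\mathcal G_1$.*

*Proof.* The matrix $k^2\Pi_T$ is a homogeneous quadratic polynomial in $\xi$, and $e^{-\nu k^2\tau}-e^{-\alpha k^2\tau}\in k^2\mathcal H$. Together with $\cos ckt=1-k^2\hat V$, this proves the first two claims.

Put $h_1=e^{-k^2at}\cos(k^3bt)$, $h_2=e^{-k^2at}k^{-1}\sin(k^3bt)$ and $D=ik(\Pi_+-\Pi_-)$. Then
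$$\begin{aligned}e^{tA}={}&e^{t\lambda_T}\Pi_T+e^{t\lambda_0}\Pi_0+\big(h_1\cos ckt-ck^2h_2\hat W\big)(I-\Pi_T-\Pi_0)\\&+\big(ch_1\hat W+h_2\cos ckt\big)D.\end{aligned} \tag{5}$$

Consider the entries of $\Pi_0$ and $D$ in the variables $(p,\varsigma,u\cdot\omega)$. By the reflection symmetry, the entries coupling $u\cdot\omega$ to $(p,\varsigma)$ are odd in $k$, and the others are even. The diagonal $u\cdot\omega$ entries vanish at $k=0$. Hence $\Pi_0$ and $D$ are analytic in $\xi$, and $cD=A_1+O(k^2)$.

By the criterion for $\Phi(\xi,tk^2)$, we have $\chi h_2\in\mathcal H$, and each of
$$\chi e^{t\lambda_T}-e^{-\nu k^2\tau},\qquad\chi e^{t\lambda_0}-e^{-\kappa k^2\tau},\qquad\chi h_1-e^{-\alpha k^2\tau}$$
lies in $k^2\mathcal H$. Comparing (5) with $G_*$ term by term gives $\chi e^{tA}-G_*\in\mathcal G_1$. Finally, $J(0)=J_0$ and $M(0)=P$. ∎

Define the local norm $[g]_\ell(x)=\big\||g|_\ell\big\|_{L^2(B(x,1))}$.

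**Proposition 5.** *For all $N,\ell$ there is $\ell'$ with the following property. If $(\partial_t+v\cdot\nabla_x-L)f=h$, $\ Ph=0$ and $[f_0]_{\ell'}\le\varepsilon\langle x\rangle^{-\ell'}$, then*
$$[f-f_*]_\ell\lesssim\varepsilon\Psi_{1,N}+\Psi_{1,N}\star[h]_{\ell'} .$$
*Also $|f_*|_\ell\lesssim\varepsilon\Psi_{0,N}$, and $|\partial_tf_*|_\ell+|\partial_x^\beta f_*|_\ell\lesssim\varepsilon\Psi_{1,N}$ for $\beta\neq0$.*

*Proof.* The bounds on $f_*$ follow from Lemmas 3 and 4.

Let $g$ be supported in $B(y,1)$. Commute powers of $x-y$ through $Z$, and use Plancherel's theorem and Lemma 2 with $n$ large. This gives
$$[Zg]_\ell(t,x)\lesssim(\tau\langle x-y\rangle)^{-N-4}[g]_{\ell'}(y)\lesssim\Psi_{1,N}(t,x-y)[g]_{\ell'}(y). \tag{6}$$
A general $g$ is a constant multiple of $\int\mathbf 1_{B(y,1)}g\,dy$. Since $GP^\perp\in\mathcal G_1$, the Duhamel term obeys the claimed bound.

For the data, write
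$$U\hat f_0-\hat f_*=Z\hat f_0+(G-G_*P)\hat f_0+G_*P\big(\hat f_0-\hat f_0(0)\big).$$
The last term corresponds to $\int(\check G_*(t,x-y)-\check G_*(t,x))Pf_0(y)\,dy$, to which we apply the mean value theorem. We conclude with $\Psi_{1,N}(t,x-y)\lesssim\langle y\rangle^{N+4}\Psi_{1,N}(t,x)$. ∎

## 3. Interaction of waves

Let
$$\Theta=\rho_0^{-3}+\tau^{-2}H^2+\tau^{-9/4},\qquad \Theta_N=\Theta\,\Omega^{-N}.$$
We have $H\le\Omega^{-1}$, $\rho_0\lesssim\tau\Omega$ and $\max(\rho_0,\rho_1)\gtrsim\tau$. Hence, for $N\ge8$,
$$\Psi_{0,N+2}\lesssim\Theta_N,\qquad\Theta_N^2\lesssim\mathcal R_N\lesssim\tau^{-1/4}\Theta_N . \tag{7}$$
The triangle inequality gives
$$\Omega(t,x)\le\Omega(t-s,x-y)\,\Omega(s,y). \tag{8}$$

**Lemma 6.** *For $N\ge8$, $\ \Psi_{1,2N}\star\Theta_N^2\lesssim\mathcal R_N$.*

*Proof.* Let $g=\Theta^2\Omega^{-8}$. By (8), it suffices to bound $\Psi_{1,N}\star g$ by $\mathcal R_N$ when $r\le ct$, and by $\tau^{-5/2}$ when $r\ge ct$. Put
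$$\tau'=1+t-s,\quad w=|y|-cs,\quad z=|x-y|-c(t-s),$$
$$\Lambda=1+cs+|y|,\qquad\Lambda'=1+c(t-s)+|x-y| .$$
The kernel is at most a constant times $\mathcal K_1+\mathcal K_2$, where
$$\mathcal K_1=(\sqrt{\tau'}+|x-y|)^{-4},\qquad\mathcal K_2=\tau'^{-5/2}\langle z/\sqrt{\tau'}\rangle^{-N}.$$
Their $L^1_y$ norms are $O(\tau'^{-1/2})$ and $O(1)$. Since $\Lambda\lesssim(1+s)\Omega(s,y)$, we have $g\lesssim g_1+g_2+g_3$, where
$$g_1=(\sqrt\Lambda+|y|)^{-6},\qquad g_2=\Lambda^{-9/2},\qquad g_3=\Lambda^{-4}\langle w/\sqrt\Lambda\rangle^{-4}.$$
Direct integration gives
$$\int g_i\,dy\lesssim(1+s)^{-3/2},\qquad\int_0^\infty g_i\,ds\lesssim\langle y\rangle^{-7/2}. \tag{9}$$

*A geometric bound.* We may assume $x\ne0$. For $\varphi\ge0$,
$$\iint_{\min(\Lambda,\Lambda')\le R}\varphi(w,z)\,dy\,ds\lesssim R^2\|\varphi\|_{L^1(\mathbb R^2)}. \tag{10}$$
To see this, use the coordinates $a=|x-y|$, $b=|y|$. The measure is $2\pi r^{-1}ab\,da\,db$, and $|a-b|\le r$, so $ab\le R(R+r)$. For fixed $(w,z)$ we have $a-b=z-w+ct-2cs$. Thus $s$ ranges over a set of measure $O(\min(r,R))$, which proves (10).

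Assume now that $r\le ct$. Then $\rho_0,\rho_1\lesssim\tau$, so each of $\tau^{-7/2}$, $\tau^{-3/2}\rho_0^{-2}$ and $\tau^{-2}\rho_1^{-3/2}$ is $O(\mathcal R_N)$.

*The kernel $\mathcal K_1$ for $s\le t/2$.* Split at $|y|=\rho_0/2$ and use (9). The contribution is $O(\rho_0^{-4}+\tau^{-1/2}\rho_0^{-7/2})=O(\rho_0^{-4})$.

*The kernel $\mathcal K_1$ for $s\ge t/2$.* Here $g_2+g_3\lesssim\tau^{-4}$, which contributes $O(\tau^{-7/2})$. For $g_1$, the set $\sqrt\tau+|y|\ge\rho_0/2$ contributes $O(\tau^{1/2}\rho_0^{-6})$. On its complement $|x-y|\ge\rho_0/2$, and the contribution is $O(\rho_0^{-4})$.

*The kernel $\mathcal K_2$ for $s\le t/2$.* We have $|z-(r-ct)|\le\Lambda$. So the set $\Lambda\le\rho_1/2$ contributes $O(\tau^{-5/2}H^N)$.

Consider a dyadic region $\Lambda\approx R\gtrsim\rho_1$. There $g_1+g_2$ is bounded by a function of $y$ alone whose integral is $O(R^{-3/2})$. Also $\int_0^{t/2}\mathcal K_2\,ds\lesssim\tau^{-2}$. For $g_3$, (10) gives $O(R^2\tau^{-2}R^{-7/2})$. Each region thus contributes $O(\tau^{-2}R^{-3/2})$, and the sum is $O(\tau^{-2}\rho_1^{-3/2})$.

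*The kernel $\mathcal K_2$ for $s\ge t/2$.* The term $g_2$ contributes $O(\tau^{-7/2})$. Since $\int\mathcal K_2\,ds\lesssim|x-y|^{-2}$, the term $g_1$ contributes at most a constant times
$$\int|x-y|^{-2}(\sqrt\tau+|y|)^{-6}dy\lesssim\tau^{-3/2}\rho_0^{-2}.$$
Next, $g_3\lesssim\tau^{-4}\langle w/\sqrt\tau\rangle^{-4}$ and $|w-(r-ct)|\le\Lambda'$. So the set $\Lambda'\le\rho_1/2$ contributes $O(\rho_1\tau^{-4}H^4)=O(\tau^{-7/2})$. On a dyadic region $\Lambda'\approx R\gtrsim\rho_1$, the inequality $\Lambda'\lesssim\tau'\langle z/\sqrt{\tau'}\rangle$ gives
$$\mathcal K_2\lesssim R^{-5/2}\langle z/\sqrt R\rangle^{-2}\min(1,\tau/R).$$
By (10), this region contributes $O(\tau^{-7/2}\min(1,\tau/R))$. The sum is $O(\tau^{-7/2}\log(2+\tau/\rho_1))=O(\tau^{-2}\rho_1^{-3/2})$.

*The case $r\ge ct$.* Now $\rho_0\gtrsim\tau$, and the calculations for $\mathcal K_1$ give $O(\tau^{-7/2})$. For $\mathcal K_2$, the range $s\le t/2$ gives $O(\tau^{-5/2})$ by (9). In the range $s\ge t/2$, the term $g_1$ is treated as above, and $g_2+g_3\lesssim\tau^{-4}$ gives $O(\tau^{-3})$. ∎

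## 4. Proof of Theorem A

Let $\{g\}_m(x)$ be the norm $\|g\|_m$ restricted to $B(x,1)\times\mathbb R^3$. Standard interpolation, (C3) and Sobolev embedding give, for all $m$ and $\epsilon>0$ and some $m'$,
$$\{g\}_m\lesssim[g]_0^{1-\epsilon}\{g\}_{m'}^\epsilon,\qquad\{\Gamma(g,h)\}_m\lesssim\{g\}_{m'}\{h\}_{m'}. \tag{11}$$
Each $\{f\}_m$ is bounded in $L^2_x\cap L^\infty_x$, uniformly in time.

Write $\phi=[f]_0$ and $\psi=\{f\}_m$. By Proposition 5, for each $N$ and all large $m$,
$$\phi\lesssim\Psi_{0,N}+\Psi_{1,N}\star\psi^2 . \tag{12}$$
For $N\ge2$ we have $\|\Psi_{j,N}(t)\|_{L^2}\lesssim\tau^{-3/4-j/2}$. Each step below is proved for all $N$, $m$ and $\epsilon>0$.

**Step 1: $\|\Omega^N\phi\|_{L^2}\lesssim\tau^{-3/4}$.** Let $y(t)=\|\min(\Omega,R)^N\phi\|_{L^2}$, which is bounded for each $R\ge1$. The truncated weight also satisfies (8). By (11), $\psi^2\lesssim\phi\,(\phi\{f\}_{m'})^{1/2}$. Apply Young's inequality to (12), with $N+2$ in place of $N$. With constants independent of $R$,
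$$y(t)\le C\tau^{-3/4}+C\int_0^t(1+t-s)^{-5/4}\big(\|f(s)\|_0\|f(s)\|_{m'}\big)^{1/2}y(s)\,ds .$$
On any interval $[0,t_0]$, Gronwall's lemma bounds $y$ independently of $R$. The coefficient $(\|f\|_0\|f\|_{m'})^{1/2}$ tends to zero, and
$$\int_0^t(1+t-s)^{-5/4}(1+s)^{-3/4}ds\lesssim\tau^{-3/4}.$$
So for large $t_0$ the part $s\ge t_0$ is absorbed in $\sup_{s\le t}(1+s)^{3/4}y(s)$. Now let $R\to\infty$.

If $\sup_t\|f\|_{m'}$ is small, the same absorption with $N=0$ and $t_0=0$ proves decay without assuming it. This was used in §1.3.

**Step 2: $\psi\lesssim\tau^\epsilon\Theta_N$.** By Step 1 and (11),
$$\|\Omega^N\psi\|_{L^2}+\|\psi\|_{L^\infty}\lesssim\tau^{-3/4+\epsilon}.$$
Since $\langle y\rangle\lesssim(1+s)\Omega(s,y)$, it follows that $\iint\langle y\rangle^{1/2-\epsilon}\Omega^N\psi^2\,dy\,ds<\infty$.

Multiply (12), with $N+2$ in place of $N$, by $\Omega^N$ and use (8). For $s\le t/2$ the kernel is $O(\tau^{-5/2}+(\sqrt\tau+|x-y|)^{-4})$. Splitting at $|y|=\rho_0/2$ bounds this part by
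$$C\big(\tau^{-5/2}+\rho_0^{-4}+\tau^{-2}\rho_0^{-1/2+\epsilon}\big)\lesssim\tau^\epsilon\Theta .$$
For $s\ge t/2$ use the Cauchy–Schwarz inequality in $y$. We obtain
$$\Omega^N\phi\lesssim\tau^\epsilon\Theta+\tau^{-3/4+\epsilon}\sup_{t/2\le s\le t}\|\psi(s)\|_{L^\infty}.$$
This first gives $\phi\lesssim\tau^{-3/2+\epsilon}$, and hence $\psi\lesssim\tau^{-3/2+\epsilon}$ by (11). Inserting this again gives $\phi\lesssim\tau^\epsilon\Theta_N$. Because $\Theta\ge\tau^{-9/4}$, (11) transfers the bound to $\psi$.

**Step 3: removing the loss.** Proposition 5, Lemma 6 and (7) give
$$[f-f_*]_0\lesssim\tau^{\epsilon}\mathcal R_N\lesssim\tau^{-1/8}\Theta_N .$$
The factor $\tau^{-1/8}$ and the freedom in $N$ pay for one more use of (11). Hence $\{f-f_*\}_m\lesssim\Theta_N$, and so
$$\{f\}_m\lesssim\Theta_N\qquad\text{for all }m,N. \tag{13}$$

Now apply Proposition 5 and Lemma 6 to $\partial_x^\beta f$ for $|\beta|\le2$. When $\beta\ne0$, the conserved quantities of $\partial_x^\beta f$ vanish and $|\partial^\beta_xf_*|_N\lesssim\Psi_{1,N}$. We get $[\partial_x^\beta(f-f_*)]_N\lesssim\mathcal R_N$. Sobolev embedding in $x$ completes the proof. ∎

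## 5. Proof of Theorem B

Write $L=-\nu_c+K_c$, where $\nu_c\approx\langle v\rangle^\gamma$, and let $|g|_{\infty,m}=\sup_v\langle v\rangle^m|g|$. We use two standard consequences of the cutoff estimates in [3, 18], valid for every $m\ge0$:

* $|\nu_c^{-1}\Gamma(g,h)|_{\infty,m}\lesssim|g|_{\infty,m}|h|_{\infty,m}$.
* For each $\eta>0$ one can split $K_c=K'+K''$, where $K'$ has a bounded, compactly supported kernel and $|\nu_c^{-1}K''g|_{\infty,m}\le\eta|g|_{\infty,m}$.

The next lemma localizes the $L^2$–$L^\infty$ argument of Vidav and Guo (see [7]). Given $(t,x)$, let
$$\mathcal B_R=\{(s,y):0\le s\le t,\ |t-s|+|x-y|\le R\}.$$

**Lemma 7.** *Let $g$ be a mild solution of $(\partial_t+v\cdot\nabla_x-L)g=h$ with data $g_0$. Let $m\le K$ and $\Upsilon=\sup_{\mathcal B_\infty}|g|_{\infty,K}<\infty$. For each $\eta>0$ and all $R\ge C_\eta$,*
$$\begin{aligned}|g(t,x)|_{\infty,m}\le{}&\eta\sup_{\mathcal B_R}|g|_{\infty,m}+C_\eta\sup_{\mathcal B_R}\big([g]_0+|\nu_c^{-1}h|_{\infty,m}+\mathbf 1_{s=0}|g_0|_{\infty,m}\big)\\&+C_\eta R^{-(K-m)/8}\,\Upsilon .\end{aligned}$$
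*For $R=\infty$ the inequality holds without the last term.*

*Proof.* Velocities with $\langle v\rangle\ge R^{1/8}$ are covered by the last term. For the others, integrate backwards along the characteristic for time $\min(t,R^{1/2})$. The path stays in $\mathcal B_{R/2}$. The endpoint term is either an initial value or at most $e^{-c_1R^{1/8}}\Upsilon$. Since $\int_0^\infty\nu_ce^{-\nu_cs}ds=1$, the terms with $h$ and $K''$ have the required form.

The $K'$ term is at most $C_\eta\sup_{\mathcal B_{R/2}}\int_{|v'|\le C_\eta}|g(s,y,v')|\,dv'$. Apply the same representation to $g(s,y,v')$, with a much smaller splitting parameter. The only new term is bounded by
$$C\int_0^{\min(s,R^{1/2})}e^{-a/C}\iint_{|v'|,|v''|\le C}|g(s-a,y-av',v'')|\,dv'\,dv''\,da .$$
For small $a_0$, the part $a\le a_0$ is an arbitrarily small multiple of $\sup_{\mathcal B_R}|g|_{\infty,m}$. For $a\ge a_0$, the substitution $y'=y-av'$ turns the $v'$ integral into an average over a ball of radius $Ca$. This part is therefore $O(\sup_{\mathcal B_R}[g]_0)$. ∎

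Take $\ell'$ from Proposition 5 with parameters $2N$ and $\ell=0$. Put $m=\max(N,\ell'+3)$ and $K=m+16N+64$. Define
$$\|f\|_{\mathcal X}=\sup_{t,x}\big(\Theta_N^{-1}|f|_{\infty,m}+|f|_{\infty,K}\big).$$
Given $f^1,f^2\in\mathcal X$, let $f$ solve the linear equation with data $f_0$ and source $\Gamma(f^1,f^2)$. Since $K_c$ is bounded for $|\cdot|_{\infty,K}$, this norm of $f$ is bounded on finite time intervals. Put $\varepsilon'=\varepsilon+\|f^1\|_{\mathcal X}\|f^2\|_{\mathcal X}$ and $g=f-f_*$.

By Proposition 5 and Lemma 6, $[g]_0\lesssim\varepsilon'\mathcal R_N$. The source for $g$ is
$$h=\Gamma(f^1,f^2)-(\partial_t+v\cdot\nabla_x)f_*.$$
By (7) and Proposition 5, $|\nu_c^{-1}h|_{\infty,m}\lesssim\varepsilon'\mathcal R_N$ and $|\nu_c^{-1}h|_{\infty,K}\lesssim\varepsilon'$. The data $g_0$ obey the same two bounds. Lemma 7 with $R=\infty$ and both weights equal to $K$ gives $\Upsilon\lesssim\varepsilon'$.

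Now take $R=(\tau+r)^{1/2}$. Then $\mathcal R_N(t,x)\gtrsim R^{-2N-8}$. For large $R$ we also have
$$\sup_{\mathcal B_R}\mathcal R_N\le C_N\mathcal R_N(t,x).$$
Indeed, if $r\le4c\tau$, then $\tau,\rho_0,\rho_1,\Omega$ vary by bounded factors on $\mathcal B_R$. If $r\ge4c\tau$, then throughout $\mathcal B_R$ we have $\mathcal R_N(s,y)\approx(1+s)^{(N-5)/2}r^{-N}$, which increases with $s$. For bounded $R$ we simply have $\mathcal R_N\approx1$.

For $\delta>0$, the quantity $Q_\delta=\sup|g|_{\infty,m}/(\mathcal R_N+\delta)$ is finite. Lemma 7 gives $Q_\delta\le C_N\eta Q_\delta+C_\eta\varepsilon'$. Choosing $\eta$ small and letting $\delta\to0$, we obtain
$$|f-f_*|_{\infty,m}\lesssim\varepsilon'\mathcal R_N,\qquad\|f\|_{\mathcal X}\lesssim\varepsilon+\|f^1\|_{\mathcal X}\|f^2\|_{\mathcal X}.$$
The contraction principle proves Theorem B. ∎

By Leibniz's rule, the same contraction works for the norm $\sum_{|\beta|\le j}\|\partial_x^\beta f\|_{\mathcal X}$. Also $\|\Theta_N\|_{L^2}\lesssim\tau^{-3/4}$. So small, smooth, localized data give $K$-regular solutions in case (a) with $\gamma\ge0$, for any prescribed $K$.

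## 6. Proof of Theorem C

In this section $\Gamma$ stands for $\Gamma(f,f)$, and $S=t\partial_t+x\cdot\nabla_x$.

### 6.1 Regularity under scaling

**Lemma 8.** *For all $j,m$ we have $\|S^jf\|_m\lesssim\tau^{-3/4}$ and $\|f-f_*\|_m\lesssim\tau^{-1}$.*

*Proof.* Use the equation to replace time derivatives. Then (13) and $r\lesssim\tau\Omega$ give the crude bound $\|S^jf\|_m\lesssim\tau^j$ for every $m$.

The operator $\tilde S=t\partial_t-\xi\cdot\nabla_\xi$ preserves $\mathcal H$ and annihilates $\xi_i\hat W$ and $\xi_i\xi_j\hat V$. So it preserves $\mathcal G_0$ and $\mathcal G_1$. Symbols in these classes have $L^2_\xi$ norms $O(\tau^{-3/4})$ and $O(\tau^{-5/4})$ respectively. In particular $\|S^jf_*\|_m\lesssim\tau^{-3/4}$.

Differentiating under dilation gives
$$S(Uf_0)=(\tilde SU)f_0+U(x\cdot\nabla f_0),\qquad S(U\star h)=(\tilde SU)\star h+U\star(S+1)h .$$
Iterate these identities and decompose as in Proposition 5. The terms $\tilde S^iZ$ are controlled by the second part of Lemma 2, with $n$ large. For the terms in $\mathcal G_1$, take the source in $L^1_x$. By (C3) we obtain, for some $m'$,
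$$\|S^j(f-f_*)\|_0\lesssim\tau^{-5/4}+\sum_{a+b\le j}\int_0^t(1+t-s)^{-5/4}\|S^af\|_{m'}\|S^bf\|_{m'}\,ds .$$
For $j=0$, (13) makes the right side $O(\tau^{-5/4})$. Interpolation then gives $\|f-f_*\|_m\lesssim\tau^{-1}$.

Let $j\ge1$ and assume the first claim for lower orders. Suppose that $\|S^jf\|_m\lesssim\tau^d$ for all $m$. Then the right side is $O(\tau^{\max(d-3/4,\,-5/4)})$. Interpolation with the crude bound gives $\|S^jf\|_m\lesssim\tau^{\max(d-1/2,\,-3/4)}$ for all $m$. Starting from $d=j$, finitely many repetitions reach $d=-3/4$. ∎

Consequently, for all $j$ and $\ell$,
$$\|S^j\Gamma\|_{L^1_xL^2_\ell}\lesssim\tau^{-3/2},\qquad\|\Gamma-\Gamma(f_*,f_*)\|_{L^1_xL^2_\ell}\lesssim\tau^{-7/4}. \tag{14}$$

### 6.2 The pressure kernel

We have $p\circ J=p$ and $p\circ\Pi_T=0$. We claim that $p\circ\Pi_0=O(k^2)$. Its two scalar entries are even in $k$ and vanish at $k=0$. Since $\Pi_0$ has rank one, the remaining entry is the product of the $p$-component of the right eigenvector and the $u$-component of the left eigenvector. Both vanish at $k=0$, which proves the claim.

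For $Ph=0$, define the stress and heat flux
$$\Sigma[h]=-\langle L^{-1}h,v\otimes v\sqrt\mu\rangle,\qquad q[h]=-\tfrac13\langle L^{-1}h,v|v|^2\sqrt\mu\rangle .$$
Then $u[M_1h]=-i\Sigma[h]\xi$, $\ p[M_1h]=-i\xi\cdot q[h]$, and $p\circ A_1=-ic^2\xi\cdot u$. Also $MP^\perp=\mathcal O(k)$, $\ h_1(t,0)=1$ and $h_2(t,0)=0$. Hence (5) shows that the kernel of $p\circ GP^\perp$ is
$$\partial_i\partial_jW*\check a_{ij}+\partial_i\partial_tW*\check b_i+\sum_{|\beta|=3}\partial^\beta\check d_\beta . \tag{15}$$
Here $*$ is convolution in $x$ and repeated indices are summed. The symbols $a_{ij},b_i,d_\beta$ lie in $\mathcal H$, and
$$a_{ij}(t,0)=c^2\Sigma_{ij},\qquad b_i(t,0)=-q_i .$$
By Kirchhoff's formula, the first two terms of (15) are $O(\tau^{-5/2}H^N)$. The last is $O(\tau^{-3}\langle x/\sqrt\tau\rangle^{-N})$.

### 6.3 The limiting sources

For $g\in\mathcal N$, the function $\mu\exp(\epsilon g/\sqrt\mu)$ is a Maxwellian. Expanding $Q=0$ to second order in $\epsilon$ gives the classical identity $\Gamma(g,g)=-\frac12L(g^2/\sqrt\mu)$ (see [1]). Gaussian integration then yields
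$$\Sigma[\Gamma(g,g)]=u\otimes u-\tfrac13|u|^2I,\qquad q[\Gamma(g,g)]=\big(\tfrac53\varsigma+\tfrac23p\big)u . \tag{16}$$

Write $u_*=u^L+u^T$ for the two terms in its definition. Both $u^T$ and $\varsigma_*$ are $\tau^{-3/2}$ times fixed $L^2$ functions of $x/\sqrt\tau$. By Plancherel's theorem,
$$\int u^T\otimes u^T\,dx=\frac{7\,\bar u\otimes\bar u+|\bar u|^2I}{15\,(8\pi\nu\tau)^{3/2}},\qquad\int\varsigma_*u^T\,dx=\frac{2\,\bar\varsigma\,\bar u}{3\,(4\pi(\nu+\kappa)\tau)^{3/2}} .$$

Let $\mathsf g(z)=(4\pi\alpha\tau)^{-1/2}e^{-z^2/(4\alpha\tau)}$. The kernels of $e^{-\alpha k^2\tau}\hat W$ and $e^{-\alpha k^2\tau}k^{-2}\cos ckt$ are
$$w_0=\frac{\mathsf g(r-ct)-\mathsf g(r+ct)}{4\pi cr},\qquad w_1=\frac1{4\pi r}\int_{ct-r}^{ct+r}\mathsf g(z)\,dz .$$
We have $p_*=-\bar p\,\Delta w_1-c^2\bar u\cdot\nabla w_0$ and $u^L=-\bar p\,\nabla w_0-\nabla(\bar u\cdot\nabla w_1)$. With $\hat x=x/r$, differentiation gives
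$$p_*\simeq-\frac{\bar p+c\,\bar u\cdot\hat x}{4\pi r}\,\mathsf g'(r-ct),\qquad u^L\simeq\frac{\hat x}{c}\,p_* . \tag{17}$$
The errors are $O(t^{-5/4})$ in $L^2$, and $O(t^{-5/2})$ pointwise for $r\ge ct/2$. Also $\frac1{4\pi}\int(\mathsf g')^2dz=\frac12(8\pi\alpha\tau)^{-3/2}$. A product of a central wave $(u^T,\varsigma_*)$ with a shell wave $(u^L,p_*)$ is $o(t^{-3/2})$ in $L^1$.

Put $\Gamma^\lambda(T,X)=\lambda^{9/2}\Gamma(\lambda T,\lambda X)$ and
$$\mathfrak e_\omega=\tfrac12(8\pi\alpha T)^{-3/2}(\bar p+c\,\bar u\cdot\omega)^2\,\delta(X-cT\omega).$$
Combining (14), (16) and (17), we obtain the following limits as $\lambda\to\infty$, in distributions on $\{T>0\}$:
$$\begin{aligned}
c^2\Sigma[\Gamma^\lambda]&\to\int_{S^2}\big(\omega\otimes\omega-\tfrac13I\big)\mathfrak e_\omega\frac{d\omega}{4\pi}+\frac{7\big(\bar u\otimes\bar u-\frac13|\bar u|^2I\big)}{9(8\pi\nu T)^{3/2}}\,\delta(X),\\
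q[\Gamma^\lambda]&\to\frac2{3c}\int_{S^2}\omega\,\mathfrak e_\omega\frac{d\omega}{4\pi}+\frac{10\,\bar\varsigma\,\bar u}{9(4\pi(\nu+\kappa)T)^{3/2}}\,\delta(X).
\end{aligned}\tag{18}$$

### 6.4 Pointwise convergence

Let $x/t$ lie in a compact set $\mathcal C\subset\{0<|X|<c\}$. Fix $\delta>0$ small in terms of $\mathcal C$. Choose $\zeta\in C_c^\infty(0,1)$ equal to $1$ on $[\delta,1-\delta]$.

Within distance $10\delta t$ of $(t,x)$, Theorem A gives $f_*=O(t^{-3})$ and $[f-f_*]_0=O(t^{-7/2})$. By (11), $\{\Gamma\}_m=O(t^{-6})$ there. The following parts of Duhamel's formula for $p[f](t,x)$ are therefore $O(t^{-5})$.

* *All terms containing $Z$.* Use the first inequality of (6) with $N$ large, applied also to two $x$-derivatives.
* *The term $p[Gf_0]$.* By (5) and $p\circ\Pi_T=0$, the symbol $p\circ G$ lies in $\mathcal H+\hat W\mathcal H+\partial_t\hat W\mathcal H$. Its kernel decays faster than any power of $t$ at distance $\delta t$ from both $r=0$ and $r=ct$.
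* *The last term of (15).* Its kernel is negligible for $|x-y|\ge\delta t$ and has $L^1$ norm $O((1+t-s)^{-3/2})$. For $t-s\ge\delta t$, (9) and (13) give $O(t^{-3/2}t^{-7/2})$. For $t-s\le\delta t$ the source is $O(t^{-6})$.
* *The first two terms of (15), for $s\le\delta t$.* The source is negligible for $|y|\ge2c\delta t$, by (13). The kernel is negligible for $|y|\le2c\delta t$.
* *The first two terms of (15), for $t-s\le\delta t$.* The kernel is negligible for $|x-y|\ge2c\delta t$ and is bounded in $L^1$. On the remaining set the source is $O(t^{-6})$.

Set $\lambda=t$ and $a^\lambda_{ij}(T,X)=\lambda^3\check a_{ij}(\lambda-\lambda T,\lambda X)$, and define $b_i^\lambda$ likewise. Put $g^\lambda_{ij}=\zeta\,a_{ij}^\lambda*\Gamma^\lambda$ and $g_i^\lambda=\zeta\,b_i^\lambda*\Gamma^\lambda$. We have shown that, uniformly for $X\in\mathcal C$,
$$\lambda^{9/2}p[f](\lambda,\lambda X)=w^\lambda(1,X)+O(\lambda^{-1/2}),\qquad w^\lambda=W\star\big(\partial_i\partial_jg^\lambda_{ij}+\partial_T\partial_ig_i^\lambda\big).$$

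*The limit in distributions.* On the support of $\zeta$, the kernels $a^\lambda_{ij}$ and $b_i^\lambda$ are approximate identities of width $\lambda^{-1/2}$, with integrals $c^2\Sigma_{ij}$ and $-q_i$. So $w^\lambda$ converges in distributions, and the limit is determined by (18).

A backward sound cone from a point near $\{1\}\times\mathcal C$ meets the supports in (18) only where $\zeta=1$. Using $W=(2\pi c)^{-1}\delta(c^2t^2-r^2)$ for $t>0$, we compute for $0<r<ct$
$$W\star\big(t^{-3/2}\delta(x)\big)=\frac{(t-r/c)^{-3/2}}{4\pi c^2r},\qquad W\star\big(t^{-3/2}\delta(x-ct\omega)\big)=\frac{(2c)^{3/2}(ct-x\cdot\omega)^{1/2}}{4\pi c^2(c^2t^2-r^2)^{3/2}} .$$
Hence, near $\{1\}\times\mathcal C$, the limit is exactly the function $\mathcal P$ in (2).

*Compactness.* We have $S(a*g)=((S+3)a)*g+a*Sg$. By the definition of $\mathcal H$, the functions $S^ja^\lambda$ and $S^jb^\lambda$ are bounded in $L^1_X$ on the support of $\zeta$. By (14), $S^jg^\lambda$ is then bounded in $L^1(\mathbb R^4)$.

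The map $g^\lambda\mapsto w^\lambda$ commutes with dilations, and so with $S$. Since $L^1(\mathbb R^4)\subset H^{-3}$, both $w^\lambda$ and $S^8w^\lambda$ are bounded in $H^{-5}_{\rm loc}$.

Let $\Box=\partial_T^2-c^2\Delta$. Near $T=1$ we have $\Box w^\lambda=0$. The operator $\Box^4+S^8$ has principal symbol
$$(\eta_0^2-c^2|\eta|^2)^4+(T\eta_0+X\cdot\eta)^8,$$
so it is elliptic in $|X|<cT$. By interior elliptic regularity, $w^\lambda$ is bounded in $H^3$ near $\{1\}\times\mathcal C$. In four dimensions $H^3_{\rm loc}$ embeds compactly in $C^0_{\rm loc}$. Thus $w^\lambda\to\mathcal P$ uniformly on $\{1\}\times\mathcal C$. This proves the asymptotic formula.

### 6.5 The spherical mean

The last term of (2) is a sum of spherical harmonics of degrees one and two, so its mean is zero. In the first term, averaging over rotations replaces $(\bar p+c\,\bar u\cdot\omega)^2$ by $\bar p^2+c^2|\bar u|^2/3$.

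The averaged function is a smooth radial solution of the wave equation in $r<ct$, homogeneous of degree $-9/2$. It is therefore a multiple of
$$r^{-1}\big[(ct-r)^{-7/2}-(ct+r)^{-7/2}\big],$$
which equals $7(ct)^{-9/2}$ at $r=0$. On the other hand, at $x=0$,
$$\mathcal D_\omega\frac{(ct-x\cdot\omega)^{1/2}}{(c^2t^2-r^2)^{3/2}}=\Big(\frac{11}4-\frac{35}{12}-\frac76\Big)(ct)^{-9/2}=-\frac43(ct)^{-9/2}.$$
Since $\frac43\cdot\frac1{64}\cdot\frac17=\frac1{336}$, formula (3) follows. ∎
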